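\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\les{\lesssim}
\def\J{\mathcal{J}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\G{\mathcal{G}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\Comp{\operatorname{Comp}}
\def\Per{\operatorname{Per}}
\def\dev{\operatorname{dev}}

\begin{document}
\title{Self-similar optimal designs in compliance minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}\noindent
We determine the optimal microstructure of a planar elastic body under a uniaxial load, when compliance and volume are minimized together with a small multiple $\eps$ of the perimeter. Kohn and Wirth proved that the excess energy scales like $\eps^{2/3}$. We compute the prefactor and prove that every almost optimal design is, near most points, close to a periodic array of explicit self-similar trees.
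\end{abstract}
\maketitle

\section{Introduction}
For a rectangle $\Omega=(0,\ell)\times(0,L)$, a load $F\in(0,1)$ and a set $O\subset\Omega$, we consider the optimal design functional (see Section \ref{sec:def} for details)
\begin{equation}\label{functional}
\J_\eps(O):=\Comp(O)+|O|+\eps\Per(O).
\end{equation}
The compliance $\Comp(O)$ is the least value of $\int_\Omega|\sigma|^2$ among the symmetric divergence free fields which vanish outside $O$ and exert the same traction on $\pa\Omega$ as $\hat\sigma:=Fe_2\otimes e_2$. Thus $O$ is an elastic structure which must transmit a uniform tension between the bottom and the top of $\Omega$, and we pay for its flexibility, its weight and its complexity.

For $\eps=0$ the infimum is $2F\ell L$, and it is approached by finer and finer laminates. Kohn and Wirth \cite{KW1} proved that for small $\eps$ the excess $\inf\J_\eps-2F\ell L$ is of order $\eps^{2/3}$. Their upper bound comes from a branching construction and their constants do not match. This leaves open whether the excess divided by $\eps^{2/3}$ converges, what the limit is, and what optimal structures look like. We answer these three questions.

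Let us first describe the optimal pattern. For $k\ge1$ let
\[s_k:=(1-2^{-1/2})\,2^{-3(k-1)/2},\]
and let $r_k$ be the function equal to $-2^{-k-1}$ on the left half and to $2^{-k-1}$ on the right half of each dyadic interval of length $2^{1-k}$. For $m\in\R$ and $t\in[0,1]$ set
\begin{equation}\label{gstar}
g^*(m,t):=m-\sum_{k\ge1}\min\Big(1,\frac t{s_k}\Big)r_k(m),\qquad X^*(m,t):=Fm+(1-F)g^*(m,t).
\end{equation}
We denote by $\chi^*$ the indicator function of $\{(X^*(m,t),t)\}$, extended to $\R\times(0,2)$ by reflection across $t=1$. It is $1$-periodic in the first variable. In each period a vertical trunk of width $F$ occupies the heights $s_1<t<2-s_1$. Going down, every strut splits into two equal ones at each height $s_k$, and every strut points at the midpoint of the part of the boundary whose load it carries. The physical period will be
\begin{equation}\label{period}
p=p_\eps:=\Big(\frac{(\sqrt2-1)^2\,\eps L^2}{F(1-F)^2}\Big)^{1/3}.
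\end{equation}

\begin{theorem}\label{main}
For every $F\in(0,1)$ and $\ell,L>0$,
\[\lim_{\eps\to0}\frac{\inf\J_\eps-2F\ell L}{\eps^{2/3}}=6\,(1+\sqrt2)^{2/3}F^{1/3}(1-F)^{2/3}\,\ell L^{1/3}.\]
Equivalently, $\inf\J_\eps-2F\ell L=(6+o(1))\,\eps\ell L/p$.
\end{theorem}

We measure the distance of a function $\chi$ to the pattern, in a window of width $\Lambda$, by
\[\dev_\Lambda(\chi,\xi):=\min_{z\in\R}\int_0^2\!\!\int_\xi^{\xi+\Lambda}|\chi(\xi',t)-\chi^*(\xi'-z,t)|\,d\xi'dt.\]

\begin{theorem}\label{pattern}
Assume that $\J_\eps(O_\eps)\le\inf\J_\eps+o(\eps^{2/3})$ and let $\chi_\eps(\xi,t):=\mathbf 1_{O_\eps}(p\xi,Lt/2)$. Then for every $\Lambda>0$,
\[\lim_{\eps\to0}\frac p\ell\int_0^{\ell/p-\Lambda}\dev_\Lambda(\chi_\eps,\xi)\,d\xi=0.\]
\end{theorem}

The normalization in \eqref{functional} is no restriction.

\begin{corollary}\label{cormain}
Let the compliance be computed from the energy density $\frac1{2E}(|\sigma|^2-2\nu\det\sigma)$ of an isotropic material with Young's modulus $E>0$ and Poisson's ratio $\nu\in(-1,1)$, under the load $fe_2\otimes e_2$. Let $\alpha,\beta>0$ and assume that $F:=|f|\sqrt{\alpha/(2E\beta)}\in(0,1)$. Then Theorems \ref{main} and \ref{pattern} hold for $\beta^{-1}(\alpha\Comp(O)+\beta|O|+\gamma\Per(O))$, with $\eps=\gamma/\beta$.
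\end{corollary}

In Section \ref{sec:appli} we also deduce that the number of struts asymptotically doubles at the distances $Ls_k/2$ from the loaded sides.

The proof rests on the method by which Goldman \cite{G} solved a branched transport problem from a Dirac mass to the Lebesgue measure. His observation is that, by invariance under shear and scaling, every subtree solves the same problem as the whole tree, so that optimality reduces to an inequality on the masses at a single branching point. In our normalization he finds \cite[Cor.~1.2]{G} that for $t$ large enough, irrigating an interval of length $\phi$ from height $t$ and horizontal offset $d$ costs exactly
\begin{equation}\label{goldman}
t+2\phi^{3/2}+a\,\frac{\phi d^2}t,\qquad a:=16s_1^2=8(3-2\sqrt2),
\end{equation}
and that the minimizer is the tree $g^*$. We use \eqref{goldman} as a potential and show that it can only drop when branches merge. This gives a sharp bound and a stability statement when the number of trees diverges, a situation not covered in \cite{G}. Our argument is self-contained and needs no computer assistance.

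Two difficulties are specific to elasticity. The first is in the lower bound. Discarding the horizontal stress $\sigma_{11}$ turns \eqref{functional} into a scalar flux problem, but loses a factor two in front of $\sigma_{12}^2$. We use instead the exact identity
\begin{equation}\label{identity}
\int_\Omega|\sigma|^2+|O|-2F\ell L=\int_\Omega(\sigma_{22}-\sigma_{11}-\mathbf 1_O)^2+4\sigma_{12}^2,
\end{equation}
whose right-hand side gives no pointwise control on $\sigma_{11}$. Compactness is recovered by a compensation argument, and removing the width of the struts then leads to Goldman's functional for every $F$. The second difficulty is that the slanted struts of $\chi^*$ do not balance a purely vertical load. We add thin horizontal bars in compression, on which the integrand in \eqref{identity} vanishes, and we show that the joints can be equilibrated at a negligible cost.

Most rigorous results on branched microstructures are scaling laws. We mention \cite{KM} for martensites, \cite{CCKO} for type-I superconductors and \cite{KW1,KW2,PW} for compliance minimization. Asymptotic self-similarity in a weak sense was proved for the Kohn--M\"uller model in \cite{C}. The existence of a limiting prefactor is known for ferromagnets \cite{OV}, and a limit problem was derived for superconductors in \cite{CGOS}, but in neither case is the constant or the pattern explicit. The explicit minimizer of \cite{G} concerns a reduced model, whose variants with weak boundary conditions are studied in \cite{DGR,CGK}. For \eqref{functional}, the scaling law of \cite{KW1} is to our knowledge the best previous result.

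Several of our tools are borrowed. The determinant as a null Lagrangian is classical in optimal design \cite{KS,AK}, and the independence of $\nu$ is an instance of \cite{CLM}. Horizontal members already appear in the construction of \cite{KW1}. The description of planar trees by monotone maps is as in \cite{DGR}, and Lemma \ref{nested} is a substitute for the no-loop lemma of \cite{CGOS}. Describing a pattern by its blow-ups at typical points follows \cite{AM}.

Section \ref{sec:def} defines the functional and proves \eqref{identity}. The reduced problem is solved in Section \ref{sec:irrig}. Section \ref{sec:lower} contains the lower bound and the proof of Theorem \ref{pattern}, and Section \ref{sec:upper} the upper bound. We close with applications and open problems in Section \ref{sec:appli}. The estimate for a single joint is in Appendix \ref{appendix}.

\medskip
\textbf{Notation.} We set $T:=L/2$. We write $A\les B$ if $A\le CB$ with $C$ depending only on $F,\ell,L$, and $A\simeq B$ if $A\les B\les A$. Further dependences are shown by subscripts. Subsequences are not relabeled.

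\section{The variational problem and the excess energy}\label{sec:def}
\begin{definition}
For a set $O\subset\Omega$ of finite perimeter, $\Sigma(O)$ is the set of $\sigma\in L^2(\Omega;\R^{2\times2}_{\rm sym})$ which vanish a.e. outside $O$ and satisfy
\begin{equation}\label{equil}
\int_\Omega(\sigma-\hat\sigma):\nabla u=0\qquad\text{for every }u\in H^1(\Omega;\R^2).
\end{equation}
We let $\Comp(O):=\inf_{\sigma\in\Sigma(O)}\int_\Omega|\sigma|^2$, and $\Per(O)$ is the perimeter of $O$ in $\Omega$.
\end{definition}
The infimum is attained whenever $\Sigma(O)$ is not empty. Counting also $\pa O\cap\pa\Omega$ in the perimeter would change $\J_\eps$ by $O(\eps)$, which does not affect our results.

\begin{lemma}\label{lemidentity}
Let $\sigma\in\Sigma(O)$. Then $\int_\Omega\det\sigma=0$ and \eqref{identity} holds. Moreover, there are $\Psi,\Theta\in H^1(\Omega)$ such that
\[\nabla\Psi=(\sigma_{22},-\sigma_{12}),\qquad\nabla\Theta=(-\sigma_{12},\sigma_{11}),\qquad\Psi=Fx\ \text{ and }\ \Theta=0\ \text{ on }\pa\Omega.\]
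\end{lemma}
\begin{proof}
By \eqref{equil}, the extension by zero $\tilde\sigma$ of $\sigma-\hat\sigma$ is divergence free in $\R^2$. Its rows have stream functions which vanish outside $\Omega$, and this gives $\Psi-Fx$ and $\Theta$. In particular $\int\tilde\sigma=0$, and $\int\det\tilde\sigma=0$ since $\det\tilde\sigma$ is the Jacobian of a map in $H_0^1(\Omega;\R^2)$. Hence $\int_\Omega\det\sigma=\int\det\tilde\sigma+F\int\tilde\sigma_{11}=0$. Since $\sigma=\mathbf 1_O\sigma$,
\[(\sigma_{22}-\sigma_{11}-\mathbf 1_O)^2+4\sigma_{12}^2=|\sigma|^2+\mathbf 1_O-2\det\sigma-2(\sigma_{22}-\sigma_{11}),\]
and \eqref{identity} follows by integration.
\end{proof}

\section{Irrigation of the Lebesgue measure on a long interval}\label{sec:irrig}
\begin{definition}
For a bounded open interval $I$, let $\A(I)$ be the set of $g\in H^1((0,1);L^2(I))$ such that $g(m,0)=m$ and $g(\cdot,t)$ is nondecreasing for every $t$. Let $S_g(t)$ be the essential range of $g(\cdot,t)$ and $N_g(t)$ its cardinality. We set
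\[\K(g):=\int_0^1\!\!\int_I|\pa_tg|^2,\qquad\E(g;I):=\int_0^1N_g(t)\,dt+a\K(g).\]
\end{definition}
This is the functional of \cite{G} in Lagrangian variables, with a free condition at $t=1$. We will use three elementary facts.

First, for $m$ in a set of full measure, the curves $g(m,\cdot)$ belong to $H^1(0,1)$, start at $m$ and are ordered.

Second, if $\K(g_n)$ is bounded, then by the theorems of Helly and Arzel\`a--Ascoli a subsequence converges in $C([0,1];L^1(I))$ to an element of $\A(I)$. Both $\K$ and $N_g(t)$, for each $t$, are lower semicontinuous for this convergence.

Third, if $N_g(t)<\infty$, call \emph{steps} the maximal intervals $J$ on which $g(\cdot,t)$ is constant, and let $d_J$ be the value on $J$ minus the midpoint of $J$. Then
\begin{equation}\label{steps}
\sum_J\Big(|J|d_J^2+\frac{|J|^3}{12}\Big)=\int_I|g(m,t)-m|^2dm\le t\int_0^t\!\!\int_I|\pa_tg|^2.
\end{equation}

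Let us check that $g^*$ is admissible. We have $m=\lfloor m\rfloor+\frac12+\sum_kr_k(m)$. Suppose that $0=\lambda_0\le\lambda_1\le\lambda_2\le\dots$ and $\lambda_k=1$ for $k>K$. Then $m-\sum_k\lambda_kr_k(m)$ is constant on the dyadic intervals of length $2^{-K}$. Its jump at an odd multiple of $2^{-j}$, $1\le j\le K$, or at an integer for $j=0$, is
\begin{equation}\label{jump}
2^{-j}(1-\lambda_j)-\sum_{i=j+1}^K2^{-i}(1-\lambda_i)\ge2^{-K}(1-\lambda_j).
\end{equation}
Therefore $g^*(\cdot,t)$ is nondecreasing, and for $s_{k+1}\le t<s_k$ (with $s_0:=1$) its steps are exactly the dyadic intervals of length $2^{-k}$. We write $N^*(t):=2^k$ for such $t$. By orthogonality of the $r_k$, on $I=(0,1)$ we have
\begin{equation}\label{energystar}
\int_0^1N^*=1+\sum_{k\ge1}2^{k-1}s_k=2,\qquad a\K(g^*)=a\sum_{k\ge1}\frac{4^{-k-1}}{s_k}=1.
\end{equation}
We let $g^*_z(m,t):=z+g^*(m-z,t)$. The two results of this section are the following.

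\begin{proposition}\label{lowerred}
Every $g\in\A(I)$ satisfies $\E(g;I)\ge3|I|$. If $I=(0,1)$ and equality holds, then $g=g^*$.
\end{proposition}

\begin{proposition}\label{stabred}
Let $g_n\in\A(I_n)$ with $|I_n|\to\infty$ and $\E(g_n;I_n)/|I_n|\to3$, and let $c>0$. There are sets $G_n\subset I_n$, with $|I_n\setminus G_n|\le c|I_n|$ for large $n$, with the following property. If $m_n\in G_n$, every subsequence of $g_n(m_n+\cdot,\cdot)-m_n$ has a further subsequence which converges in $C([0,1];L^1_{\rm loc}(\R))$ to some $g^*_z$.
\end{proposition}

We start with the inequality which governs a single branching point.

\begin{lemma}\label{scalar}
For $t,\alpha,\beta>0$,
\[\omega(t,\alpha,\beta):=t+\frac{a\,\alpha\beta(\alpha+\beta)}{4t}-2\big((\alpha+\beta)^{3/2}-\alpha^{3/2}-\beta^{3/2}\big)\ge0,\]
with equality if and only if $\alpha=\beta$ and $t=s_1(\alpha+\beta)^{3/2}$.
\end{lemma}
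\begin{proof}
By scaling we may assume that $\alpha+\beta=1$. The sum of the first two terms is at least $\sqrt{a\alpha\beta}=2(2-\sqrt2)\sqrt{\alpha\beta}$, with equality only for $t=\frac12\sqrt{a\alpha\beta}$. Let $u:=\sqrt\alpha+\sqrt\beta\in(1,\sqrt2]$. Then $2\sqrt{\alpha\beta}=u^2-1$ and $2(1-\alpha^{3/2}-\beta^{3/2})=(u-1)^2(u+2)$, so that
\[\frac{1-\alpha^{3/2}-\beta^{3/2}}{\sqrt{\alpha\beta}}=u-\frac2{u+1}\le2-\sqrt2.\]
Equality holds only for $u=\sqrt2$, that is for $\alpha=\beta$.
\end{proof}

We say that $h\in\A(I)$ is \emph{nested} if, whenever $h(\cdot,s)$ is constant on an interval, so is $h(\cdot,t)$ for all $t\ge s$. The next lemma reroutes the mass inside a given network so that it becomes nested.

\begin{lemma}\label{nested}
If $\E(g;I)<\infty$, there is a nested $h\in\A(I)$ such that $\K(h)\le\K(g)$ and $S_h(t)\subset S_g(t)$ for a.e. $t$.
\end{lemma}
\begin{proof}
Since $S_g(t)$ is finite for a.e. $t$, the constraint $S_h(t)\subset S_g(t)$ is closed. Hence $\K$ has a nonempty compact set of minimizers under this constraint. Among them choose $h$ which minimizes $\int_0^1\int_Ih$.

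Assume that $h(\cdot,s)$ is constant on $J$. For a.e. $m_0\in J$, replacing $h(m,t)$ by $h(m_0,t)$ on $J\times(s,1]$ gives a competitor. Thus the function $m_0\mapsto\int_s^1|\pa_th(m_0,t)|^2dt$ is a.e. at least equal to its average over $J$, so it is constant. All these competitors therefore minimize $\K$ as well. The same argument now shows that $m_0\mapsto\int_s^1h(m_0,t)\,dt$ is constant on $J$. Since the curves are ordered, they coincide on $[s,1]$.
\end{proof}

If $h$ is nested and has finite energy, then $N_h$ is nonincreasing and finite on $(0,1]$. We call \emph{basins} the steps of $h(\cdot,1)$. Different basins never share a value, so $\E(h;I)$ is the sum of the energies of the basins.

\begin{lemma}\label{potential}
If $h$ is nested, has finite energy and $B$ is a basin, then $\E(h;B)\ge1+2|B|^{3/2}$. If $B=(0,1)$ and equality holds, then $h=g^*$ on $B$.
\end{lemma}
\begin{proof}
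We restrict $h$ to $B$ and sum \eqref{goldman} over the steps of $h(\cdot,t)$:
\[W(t):=\sum_J\Big(t+2|J|^{3/2}+a\frac{|J|d_J^2}t\Big).\]
We have $tN_h(t)\le\int_0^tN_h\to0$ as $t\to0$. By \eqref{steps}, $\sum_J|J|d_J^2=o(t)$ and $\max_J|J|\to0$. Hence $W(0+)=0$.

On each interval $[t_0,1]$ with $t_0>0$, the steps change only at finitely many times, at which some of them merge. Between these times,
\[W'=N_h+a\int_B|\pa_th|^2-a\sum_J|J|\Big(d_J'-\frac{d_J}t\Big)^2.\]
Suppose that adjacent steps of lengths $\alpha,\beta$ merge at time $t$. Their midpoints are at distance $(\alpha+\beta)/2$, so their offsets $d_1,d_2$ and the offset $d$ of their union satisfy
\[\alpha d_1^2+\beta d_2^2=(\alpha+\beta)d^2+\tfrac14\alpha\beta(\alpha+\beta).\]
Thus $W$ drops by $\omega(t,\alpha,\beta)$. We treat a merger of more than two steps as successive binary mergers at the same time. Altogether,
\[\E(h;B)=1+2|B|^{3/2}+a|B|d_B(1)^2+\sum_{\rm mergers}\omega+a\int_0^1\sum_J|J|\Big(d_J'-\frac{d_J}t\Big)^2dt,\]
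and the inequality follows from Lemma \ref{scalar}.

In case of equality, every merger joins two equal intervals at a time determined by their length. In particular all mergers are binary. Since $\max_J|J|\to0$, every step comes from a merger. For $B=(0,1)$ the steps are thus those of $g^*$ at every time. Finally $d_B(1)=0$ and $d_J/t$ is constant between mergers. Together with the continuity of the curves, this determines $h$ downwards from $t=1$. Since $g^*$ has these properties, $h=g^*$.
\end{proof}

\begin{lemma}\label{ontree}
Let $g\in\A(I)$. If for a.e. $(m,t)$ the number $g(m,t)$ is a value of $g^*_z(\cdot,t)$ on $\R$, then $g=g^*_z$.
\end{lemma}
\begin{proof}
Assume that $z=0$. The union of the branches of $g^*$ is closed and locally finite in $\R\times(0,1]$, so it contains the graph over $(0,1]$ of $\gamma:=g(m,\cdot)$ for a.e. $m$. For $s>0$ let $J_s$ be the step of $g^*(\cdot,s)$ with value $\gamma(s)$. Branches only merge as $t$ increases, so by continuity $\gamma(t)$ is the value of $g^*(\cdot,t)$ on $J_s$ for all $t\ge s$. As $s\to0$ we have $|J_s|\to0$ and $g^*(\cdot,s)\to\rm id$ uniformly, so that $J_s$ converges to the point $\gamma(0)=m$. If $m$ is not dyadic, this gives $\gamma=g^*(m,\cdot)$.
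\end{proof}

\begin{proof}[Proof of Proposition \ref{lowerred}]
We may assume that the energy is finite. Let $h$ be given by Lemma \ref{nested}. For a basin $B$ of $h$, Lemma \ref{potential} gives
\begin{equation}\label{defect}
\Delta_B:=\E(h;B)-3|B|\ge\big(|B|^{1/2}-1\big)^2\big(2|B|^{1/2}+1\big)\ge0.
\end{equation}
Therefore
\begin{equation}\label{slack}
\E(g;I)-3|I|\ge\int_0^1(N_g-N_h)\,dt+\sum_B\Delta_B\ge0.
\end{equation}
If $I=(0,1)$ and equality holds, there is a single basin, $h=g^*$ and $S_g(t)=S_h(t)$ for a.e. $t$. We conclude by Lemma \ref{ontree}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stabred}]
\textit{Step 1 (Choice of $G_n$).} Let $h_n$ be given by Lemma \ref{nested}. By \eqref{slack}, both $\int(N_{g_n}-N_{h_n})$ and $\sum_B\Delta_B$ are $o(|I_n|)$. Let $U_n$ be the set of $(m,t)$ such that $g_n(m,t)\notin S_{h_n}(t)$. Its slice at time $t$ consists of $N_{g_n}(t)-N_{h_n}(t)$ steps of $g_n(\cdot,t)$. By H\"older's inequality and \eqref{steps},
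\[|U_n|\le\big(12\K(g_n)\big)^{1/3}\Big(\int_0^1(N_{g_n}-N_{h_n})\Big)^{2/3}=o(|I_n|).\]
For an integer $k\ge1$ let $V_k(m):=(m-k,m+k)$, and let $\Delta^k_n(m)$ be the sum of $\Delta_B$ over the basins which meet $V_k(m)$. By \eqref{defect}, $\Delta_B\ge|B|$ if $|B|\ge4$. Hence
\[\int_{I_n}\min(1,\Delta_n^k)\le(4+2k)\sum_B\Delta_B=o(|I_n|).\]
By Markov's inequality and a diagonal argument, there are $k_n\to\infty$ and $\theta_n\to0$ such that, for $m$ outside a set of measure $o(|I_n|)$,
\[V_{k_n}(m)\subset I_n,\qquad\Delta_n^{k_n}(m)+\big|U_n\cap(V_{k_n}(m)\times(0,1))\big|\le\theta_n.\]
We let $G_n$ be the set of such $m$ for which, in addition, $\int_0^1\int_{V_k(m)\cap I_n}|\pa_tg_n|^2\le Ck2^k/c$ for every $k$. If $C$ is a large universal constant, Markov's inequality gives $|I_n\setminus G_n|\le c|I_n|$ for large $n$.

\textit{Step 2 (The limit).} After a translation, $m_n=0$. Along a subsequence $g_n$ converges locally to some $g$. By \eqref{defect}, the basins near the origin have lengths tending to one, so we may assume that they converge to the intervals $(z+i,z+i+1)$, $i\in\Z$. Their energies tend to $3$. By lower semicontinuity and Proposition \ref{lowerred}, $h_n\to g^*_z$ locally.

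Let $N_n^i(t)$ be the number of values of $h_n(\cdot,t)$ on the $i$-th basin. Both terms of the energy are lower semicontinuous and their sum converges, so $\int N_n^i\to\int N^*$. Since also $\liminf N_n^i\ge N^*$ pointwise, $N_n^i\to N^*$ in $L^1$. Passing to a subsequence, for a.e. $t$ and every $i$ we have $N^i_n(t)=N^*(t)$ for large $n$. Each value of $g_z^*(\cdot,t)$ is a limit of values of $h_n(\cdot,t)$. By counting, all the values of $h_n(\cdot,t)$ on the $i$-th basin converge to values of $g^*_z(\cdot,t)$. By monotonicity, a bounded sequence of values of $h_n(\cdot,t)$ involves only finitely many indices $i$.

Finally, we may assume that $g_n\to g$ and $\mathbf 1_{U_n}\to0$ a.e. Then for a.e. $(m,t)$ the number $g(m,t)$ is a limit of elements of $S_{h_n}(t)$, hence a value of $g^*_z(\cdot,t)$. Lemma \ref{ontree} gives $g=g_z^*$.
\end{proof}

\section{From elasticity to irrigation}\label{sec:lower}
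In this section we prove the lower bound in Theorem \ref{main} and, granting the upper bound, Theorem \ref{pattern}. By \eqref{period},
\begin{equation}\label{defb}
b:=\frac{2p^3}{\eps T^2}=\frac a{F(1-F)^2}.
\end{equation}

\begin{definition}
Let $Q_R:=(0,R)\times(0,2)$. We denote by $\B_R$ the set of $\psi\in H^1(Q_R)$ such that $\psi(\xi,0)=\psi(\xi,2)=F\xi$, $\chi:=\pa_\xi\psi\in\{0,1\}$ a.e. and $(1-\chi)\pa_t\psi=0$ a.e. We set
\[\G(\psi):=\frac12|\pa_\xi\chi|(Q_R)+b\int_{Q_R}|\pa_t\psi|^2,\qquad D_\Lambda(\chi):=\int_0^{R-\Lambda}\dev_\Lambda(\chi,\xi)\,d\xi.\]
\end{definition}
No condition is imposed on the lateral sides of $Q_R$.

\begin{proposition}\label{euler}
For $R$ large and $\psi\in\B_R$ we have $\G(\psi)\ge6R-CR^{1/3}$. Moreover, for every $\Lambda,\eta>0$ there is $\theta\in(0,1)$ such that if $R\ge1/\theta$ and $\G(\psi)\le(6+\theta)R$, then $D_\Lambda(\pa_\xi\psi)\le\eta R$.
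\end{proposition}
\begin{proof}
\textit{Step 1 (Lagrangian variables).} We may assume that $\G(\psi)\le7R$. For every $t$, the function $\psi(\xi,t)-F\xi$ is $1$-Lipschitz in $\xi$ and its squared $L^2$ norm is at most $7R/b$. It is thus bounded by $CR^{1/3}$, and $\psi$ is continuous. Let $I:=(C'R^{1/3},R-C'R^{1/3})$, with $C'$ so large that $\psi(0,t)<Fm<\psi(R,t)$ for all $m\in I$ and all $t$. Define
\[X(m,t):=|\{\xi\in(0,R):\psi(\xi,t)<Fm\}|,\qquad g(m,t):=\frac{X(m,t)-Fm}{1-F}.\]
Then $t\mapsto X(\cdot,t)$ is continuous in $L^1(I)$ and $X(m,0)=X(m,2)=m$. For a.e. $t$, the set $\{\chi(\cdot,t)=1\}$ is a finite union of intervals. The function $X(\cdot,t)$ then has slope $F$ apart from upward jumps, and each jump corresponds to two jumps of $\chi(\cdot,t)$. Thus $g(\cdot,t)$ is a nondecreasing step function with at most $1+\frac12|\pa_\xi\chi(\cdot,t)|(0,R)$ values.

For $\zeta\in C_c^\infty(I\times(0,2))$ let $Z(m,t):=\int_m^\infty\zeta(m',t)\,dm'$. By Fubini's theorem and the chain rule,
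\[\int_0^2\!\!\int_IX\,\pa_t\zeta=\int_{Q_R}(\pa_tZ)(\psi/F,t)=\frac1F\int_{Q_R}\zeta(\psi/F,t)\,\pa_t\psi.\]
We have $\pa_t\psi=\chi\pa_t\psi$ and $\int_{Q_R}\zeta^2(\psi/F,t)\chi=F\|\zeta\|_{L^2}^2$. The Cauchy--Schwarz inequality therefore gives $F\|\pa_tX\|_{L^2}^2\le\|\pa_t\psi\|_{L^2}^2$. Let $\bar g(m,t):=g(m,2-t)$. Then $g,\bar g\in\A(I)$ and, by \eqref{defb},
\begin{equation}\label{transfer}
\E(g;I)+\E(\bar g;I)\le\G(\psi)+2.
\end{equation}
The first claim now follows from Proposition \ref{lowerred}.

\textit{Step 2 (Stability).} Suppose that the second claim fails. Since $\dev_\Lambda\le2\Lambda$, there are $c>0$, $R_n\to\infty$ and $\psi_n\in\B_{R_n}$ with $\G(\psi_n)\le(6+o(1))R_n$, such that $\dev_\Lambda(\chi_n,\cdot)\ge c$ on a subset of $I_n$ of measure at least $3c|I_n|$. By \eqref{transfer} and Proposition \ref{lowerred}, both $g_n$ and $\bar g_n$ satisfy the assumptions of Proposition \ref{stabred}. Hence we can choose $m_n$ with $\dev_\Lambda(\chi_n,m_n)\ge c$ such that, after translation by $m_n$ and along a subsequence, $g_n\to g^*_z$ and $\bar g_n\to g^*_{z'}$. These limits agree at $t=1$, so $z-z'\in\Z$.

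The map $X_n(\cdot,t)$ pushes $F\,dm$ forward to $\chi_n(\cdot,t)\,d\xi$ on the range that it covers. It follows that $\chi_n(m_n+\cdot,\cdot)$ converges weakly to $\chi^*(\cdot-z,\cdot)$. The limit is an indicator function, so the convergence holds in $L^1_{\rm loc}$. This contradicts the choice of $m_n$.
\end{proof}

Now let $\sigma\in\Sigma(O)$ and consider a \emph{window} $(x_0,x_0+Rp)\times(0,L)\subset\Omega$. We regard $\sigma$, $\Theta$ and $\chi:=\mathbf 1_O$ as functions of $(\xi,t)\in Q_R$ through $x=x_0+p\xi$ and $y=Tt$, and we let $\psi:=(\Psi-Fx_0)/p$. Then
\[\pa_\xi\psi=\sigma_{22},\qquad\pa_t\psi=-\frac Tp\sigma_{12},\qquad\pa_t\Theta=T\sigma_{11}.\]
We define the energy of the window by
\[\G_\eps:=\frac p{2\eps}\int_{Q_R}(\pa_\xi\psi-\sigma_{11}-\chi)^2+b\int_{Q_R}|\pa_t\psi|^2+\frac12|\pa_\xi\chi|(Q_R).\]
By \eqref{identity} and \eqref{defb}, if $\sigma$ realizes $\Comp(O)$, then for every family of disjoint windows
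\begin{equation}\label{sumwindows}
\eps L\sum\G_\eps\le\J_\eps(O)-2F\ell L.
\end{equation}

\begin{lemma}\label{compact}
Fix $R,M>0$. If $\eps$ is small enough, then for every window with $\G_\eps\le7R$ and
\begin{equation}\label{good}
\int_{Q_R}|\sigma|^2\le M,\qquad\int_{Q_R}\Theta^2\le\eps^{1/3},
\end{equation}
there is $\bar\psi\in\B_R$ such that $\G(\bar\psi)\le\G_\eps+1$ and $\|\chi-\pa_\xi\bar\psi\|_{L^1(Q_R)}\le1$.
\end{lemma}
\begin{proof}
Consider a sequence of such windows with $\eps_n\to0$. It is enough to find a subsequence and $\bar\psi\in\B_R$ such that $\chi_n\to\pa_\xi\bar\psi$ in $L^1$ and $\G(\bar\psi)\le\liminf\G_{\eps_n}$.

The functions $\psi_n$ are bounded in $H^1(Q_R)$ and equal $F\xi$ at $t=0,2$. Along a subsequence they converge weakly in $H^1$ and strongly in $L^2$ to some $\bar\psi$ with the same boundary values. By \eqref{good}, $\sigma^n_{11}=\pa_t\Theta_n/T$ converges weakly to zero. Since $p/\eps\to\infty$, $\chi_n$ converges weakly to $\bar\chi:=\pa_\xi\bar\psi$, and $0\le\bar\chi\le1$.

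We claim that $\bar\chi(1-\bar\chi)=0$. Let $\zeta\in C_c^\infty(Q_R)$, $f_n:=\zeta(1-\chi_n)$ and $f:=\zeta(1-\bar\chi)$. Since the stress vanishes in the voids, $\int f_n\pa_\xi\psi_n=0$. Let $\rho_h$ be a mollifier at scale $h$ in the variable $\xi$ alone. The $f_n$ are uniformly bounded and $\pa_\xi f_n$ is bounded as a measure, so $\|f_n-\rho_h*f_n\|_{L^2}^2\les_{\zeta,R}h$. For fixed small $h$, the strong convergence of $\psi_n$ gives
\[\int(\rho_h*f_n)\,\pa_\xi\psi_n=-\int(\rho_h'*f_n)\,\psi_n\longrightarrow\int(\rho_h*f)\,\bar\chi.\]
Hence $|\int(\rho_h*f)\bar\chi|\les_{\zeta,R}(Mh)^{1/2}$. Letting $h\to0$ proves the claim.

Thus $\bar\chi$ is an indicator function and $\chi_n\to\bar\chi$ strongly. We may now pass to the limit in $(1-\chi_n)\pa_t\psi_n=0$, so that $\bar\psi\in\B_R$. The energy bound follows from lower semicontinuity.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main} and of Theorem \ref{pattern}]
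We may assume that $\J_\eps(O_\eps)-2F\ell L\les\eps^{2/3}$. Let $\sigma$ realize $\Comp(O_\eps)$. Then $\int_\Omega|\sigma|^2\les1$ and, by Poincar\'e's inequality in $x$ and \eqref{identity},
\[\int_\Omega\Theta^2\le\ell^2\int_\Omega\sigma_{12}^2\les\eps^{2/3}.\]
Fix $\Lambda,\eta>0$, let $\theta$ be given by Proposition \ref{euler}, and fix $R\ge\max(1/\theta,\Lambda)$ large and $M>0$. Consider $\lfloor\ell/(Rp)\rfloor$ consecutive windows. By Markov's inequality, the proportion of those which violate \eqref{good} is at most $CR/M+o(1)$. We call the other ones good.

By Lemma \ref{compact} and Proposition \ref{euler}, for small $\eps$ every good window satisfies $\G_\eps\ge6R-CR^{1/3}$. If moreover $D_\Lambda(\chi)>\eta R+\Lambda$, it satisfies $\G_\eps\ge(6+\theta)R-1$. Both bounds are trivial when $\G_\eps>7R$. Let $q_\eps$ be the proportion of windows which are good and have $D_\Lambda(\chi)>\eta R+\Lambda$. Then \eqref{sumwindows} gives
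\begin{equation}\label{final}
\frac{\J_\eps(O_\eps)-2F\ell L}{\eps\ell L/p}\ge6+\theta q_\eps-CR^{-2/3}-\frac{CR}M-o(1).
\end{equation}
Letting $\eps\to0$, then $M\to\infty$ and then $R\to\infty$ proves the lower bound.

Under the assumption of Theorem \ref{pattern}, the upper bound of Section \ref{sec:upper} shows that the left-hand side of \eqref{final} tends to $6$. Hence $\limsup q_\eps\les\theta^{-1}(R^{-2/3}+R/M)$. Since $\dev_\Lambda\le2\Lambda$,
\[\frac p\ell\int_0^{\ell/p-\Lambda}\dev_\Lambda(\chi_\eps,\xi)\,d\xi\le\eta+\frac\Lambda R+2\Lambda\Big(q_\eps+\frac{CR}M+\frac\Lambda R\Big)+o(1).\]
We conclude by letting $\eps\to0$, $M\to\infty$, $R\to\infty$ and $\eta\to0$, in this order.
\end{proof}

\section{Construction of the optimal structure}\label{sec:upper}
We now prove the upper bound in Theorem \ref{main}. The following lemma, proved in Appendix \ref{appendix}, describes a joint. Let
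\[P:=\{(x,y):|x|<1,\ -\min(|x|,1-|x|)<y<1-|x|\}.\]

\begin{lemma}\label{joint}
Let $w>0$ and $V\le1/4$. Let $\kappa:(-w,w)\to[-2V,2V]$ be measurable and let $H^\pm\in[0,Vw]$ satisfy $H^+-H^-=\int_{-w}^w\kappa$. Set $S^\pm:=\{\pm(w-H^\pm)\}\times(-H^\pm/2,H^\pm/2)$. There is $\sigma'\in L^2(wP;\R^{2\times2}_{\rm sym})$ such that $\int|\sigma'|^2\les w^2V^{3/2}$ and, for every $u\in H^1(wP;\R^2)$,
\begin{equation}\label{eqjoint}
\int_{wP}\sigma':\nabla u=\int_{-w}^w\kappa(x)u_1(x,0)\,dx+\int_{S^-}u_1-\int_{S^+}u_1.
\end{equation}
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Replace $p$ by $\ell/\lceil\ell/p\rceil$, so that \eqref{defb} holds up to a factor $1+o(1)$. We work in $(0,p)\times(0,T)$ and then extend by periodicity and reflection. Let $\delta:=p/T\simeq\eps^{1/3}$. Fix an integer $k_0\ge1$, and for small $\eps$ choose $K>k_0$ with $2^{-K}\simeq\delta^{3/2}$.

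\textit{Step 1 (The struts).} We follow $g^*$ for $k_0$ generations and use a cruder branching afterwards. Let $t_0:=1$ and
\[(t_k,\tau_k):=\begin{cases}(s_k+s_{k_0+1},\ s_{k_0+1})&\text{if }1\le k\le k_0,\\(s_k,\ s_{k+1})&\text{if }k>k_0.\end{cases}\]
For $k\le K$ let $\lambda_k(t)$ be continuous, equal to $0$ for $t\le\tau_k$, equal to $1$ for $t\ge t_k$ and affine in between. For $k>K$ let $\lambda_k:=1$. Then $\lambda_k\le\lambda_{k+1}$. For $m\in(0,1)$ set
\[g(m,t):=m-\sum_{k\ge1}\lambda_k(t)r_k(m),\qquad X:=Fm+(1-F)g.\]
By \eqref{jump}, $g(\cdot,t)$ is nondecreasing, and it takes values in $[0,1]$. As in \eqref{energystar},
\begin{equation}\label{energyg}
\int_0^1N_g+a\K(g)=1+\sum_{k\le K}\Big(2^{k-1}t_k+\frac{a\,4^{-k-1}}{t_k-\tau_k}\Big)\le3+C2^{-k_0/2}.
\end{equation}
Let $y_k:=Tt_k$ and $w_k:=F2^{-k}p$. In the layer $y_{k+1}<y<y_k$, $0\le k\le K$, the set $\{(pX(m,t),Tt)\}$ consists of $2^k$ disjoint parallelograms of horizontal width $w_k$, which we call struts. A strut has slope $dx/dy=v:=\delta(1-F)\pa_tg$, and we give it the stress $(v,1)\otimes(v,1)$. Below $y_{K+1}$ there are $2^K$ vertical struts, centered in the dyadic intervals of length $p_K:=2^{-K}p$.

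For $1\le k\le K+1$, the bottom side of each strut ending at height $y_k$ is a segment of length $2w_k$, which we call a joint. Each half of it is the top side of a strut of the next layer (or of one half of a vertical strut if $k=K+1$).

\textit{Step 2 (The bars).} Let $\kappa_k(m)$ be the slope just above $y_k$ minus the slope just below. The gaps between consecutive joints at height $y_k$ are labeled by the points $m\in2^{1-k}\Z\cap(0,1)$. For such $m$, and for $m=0,1$, let $H_k(m):=Fp\int_0^m\kappa_k$. Since $\int_0^mr_k=0$,
\[H_k(m)=F(1-F)\,p\,\delta\sum_{j\,:\,\tau_j=t_k}\frac1{t_j-\tau_j}\int_0^m(-r_j).\]
The primitive of $-r_j$ takes values in $[0,4^{-j}]$. Hence $H_k\ge0$ and $H_k(0)=H_k(1)=0$. Since $t_j-\tau_j\simeq2^{-3j/2}$, there is a constant $C_{k_0}$ such that, with $V_k:=C_{k_0}2^{k/2}\delta$,
\[H_k\le V_kw_k\qquad\text{and}\qquad|v|\le V_k\ \text{ in the two layers adjacent to }y_k.\]
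We have $V_k\les_{k_0}\delta^{1/4}$ for $k\le K+1$. The ratio of $w_k$ to the heights of the adjacent layers is $O(V_k)$, and so is $p_K/y_{K+1}$ for $k=K$.

If $(x',x'')$ is the gap labeled by $m$ and $H:=H_k(m)>0$, we add the bar
\[(x'-H,x''+H)\times(y_k-H/2,y_k+H/2)\]
with the stress $-e_1\otimes e_1$. For small $\eps$ the bars are disjoint, and each one meets the struts in a set of area at most $4H^2$. Let $\sigma^0$ be the sum of the stresses of the struts and of the bars.

\textit{Step 3 (Equilibrium).} Let $u$ be a smooth vector field. A strut contributes to $\int\sigma^0:\nabla u$ the integral of $vu_1+u_2$ over its top side minus the integral over its bottom side. A bar contributes the integral of $u_1$ over its left end minus the integral over its right end. At a joint, in coordinates centered at its midpoint, the terms in $u_2$ cancel. The remaining terms are the opposite of the right-hand side of \eqref{eqjoint}, where $w=w_k$, $\kappa$ is the jump of the slope, and $H^\mp$ are the thicknesses of the bars on the left and on the right. By definition of $H_k$, we have $H^+-H^-=\int\kappa$.

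We therefore add at each joint the field $\sigma'$ of Lemma \ref{joint}. As the slopes are smaller than one, the translate of $w_kP$ lies in the struts adjacent to the joint, up to a null set. No material is added, and these translates are pairwise disjoint.

It remains to match the load. Let $\chi_K(x)$ be the indicator function of the vertical struts below $y_{K+1}$. By symmetry there is a function $A$ with $A''=\chi_K-F$ and $A=A'=0$ at the multiples of $p_K$. Let $\varphi$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. We fill the layer $0<y<p_K$ with material and use there
\[\sigma:=\begin{pmatrix}\pa_{yy}\Phi&-\pa_{xy}\Phi\\-\pa_{xy}\Phi&\pa_{xx}\Phi\end{pmatrix},\qquad\Phi:=\frac F2x^2+\varphi\Big(\frac y{p_K}\Big)A(x).\]
This field is bounded and divergence free. It equals $\hat\sigma$ near $y=0$ and $\chi_Ke_2\otimes e_2$ near $y=p_K$, and it exerts no traction on $x=0$ and $x=p$. After extension we have a polygonal set $O$ and a field $\sigma\in\Sigma(O)$.

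\textit{Step 4 (Energy).} We evaluate the right-hand side of \eqref{identity} in $(0,p)\times(0,T)$. For $\sigma^0$, the integrand equals $4v^2+v^4$ on the struts and vanishes on the bars, except on their intersection, where it is bounded. These intersections, the fields $\sigma'$ and the bottom layer give errors whose squared $L^2$ norms add up to at most
\[C\sum_{k\le K+1}2^kw_k^2V_k^{3/2}+Cp\,p_K\les_{k_0}\delta^{7/2}\sum_k2^{-k/4}+\delta^{7/2}=o(\eps).\]
By \eqref{defb}, the integral of $4v^2$ over the struts is
\[\frac{4F(1-F)^2p^3}T\,\K(g)=(1+o(1))\,\eps L\,a\K(g).\]
The struts have perimeter $(1+o(1))L\int_0^1N_g$, while the bars and the bottom layer add $O(Kp)=o(1)$. By the triangle inequality in $L^2$ and \eqref{energyg}, each of the $2\ell/p$ copies of $(0,p)\times(0,T)$ contributes at most $\eps L(3+C2^{-k_0/2}+o(1))$ to $\J_\eps(O)-2F\ell L$. Letting $\eps\to0$ and then $k_0\to\infty$ ends the proof.
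\end{proof}

\section{Applications and open problems}\label{sec:appli}
\begin{proof}[Proof of Corollary \ref{cormain}]
Divide the stress by $\operatorname{sign}(f)\sqrt{2E\beta/\alpha}$. The load becomes $\hat\sigma$, and by Lemma \ref{lemidentity} the term containing $\nu$ integrates to zero. The functional is then exactly $\J_\eps$.
\end{proof}

Convergence in $L^1$ does not by itself exclude additional thin struts. Our second application shows that they are negligible, so that period doubling can be read off by counting. We extend $N^*$ to $(0,2)$ by reflection.

\begin{theorem}\label{doubling}
Under the assumption of Theorem \ref{pattern}, let $n_\eps(t)$ be half the number of jumps of $\chi_\eps(\cdot,t)$ in $(0,\ell/p)$. Then $\frac p\ell n_\eps\to N^*$ in $L^1(0,2)$.
\end{theorem}
\begin{proof}
For $\lambda<1$ we have $\inf\J_{\lambda\eps}\le\J_\eps(O_\eps)-(1-\lambda)\eps\Per(O_\eps)$. Applying Theorem \ref{main} and letting $\lambda\to1$ gives $\Per(O_\eps)\le(4+o(1))\ell L/p$. Hence
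\[\limsup_{\eps\to0}\frac p\ell\int_0^2n_\eps\le4=\int_0^2N^*.\]
By Theorem \ref{pattern}, every sequence $\eps\to0$ has a subsequence such that, for a.e. $t$ and every integer $\Lambda$, the average over $\xi$ of
\[\min_z\int_\xi^{\xi+\Lambda}|\chi_\eps(\xi',t)-\chi^*(\xi'-z,t)|\,d\xi'\]
tends to zero. When this quantity is small enough in terms of $t$ and $\Lambda$, the function $\chi_\eps(\cdot,t)$ has at least $2(\Lambda-1)N^*(t)$ jumps in $(\xi,\xi+\Lambda)$. Averaging in $\xi$ and letting $\Lambda\to\infty$ gives $\liminf\frac p\ell n_\eps(t)\ge N^*(t)$ for a.e. $t$. The two inequalities imply convergence in $L^1$.
\end{proof}

Our results are asymptotic. Since Lemma \ref{compact} is proved by compactness, we obtain no rate in Theorem \ref{main}. Moreover, Theorem \ref{pattern} allows the phase $z$ to drift slowly along the sample. This cannot be avoided for almost minimizers, but it is natural to ask whether exact minimizers are close to a single periodic array.

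The prefactors for a shear load \cite{KW2} and for a uniaxial load in three dimensions \cite{PW} are not determined here. In the first case the known constructions have two families of struts at different scales. In the second case the steps of Section \ref{sec:irrig} become planar regions, and a potential such as \eqref{goldman} would have to depend on their shape.

\appendix
\section{}\label{appendix}
\begin{proof}[Proof of Lemma \ref{joint}]
By scaling we may assume that $w=1$. The polygon $P$ is a Lipschitz domain. Let $\mathcal L(u)$ denote the right-hand side of \eqref{eqjoint}. It vanishes on constants since $H^+-H^-=\int\kappa$. It also vanishes on $u=(-y,x)$, since $S^\pm$ are symmetric with respect to $y=0$.

By the trace inequality in the triangle $P\cap\{y>0\}$, the first term of $\mathcal L(u)$ is at most $CV\|u\|_{H^1(P)}$ in absolute value. Let $H:=H^+\le1/4$. The square $Q:=(1-2H,1-H)\times(-H/2,H/2)$ is contained in $P$ and has $S^+$ as a side. By H\"older's inequality and the embedding of $H^1(P)$ in $L^8(P)$,
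\[\int_{S^+}|u_1|\le\frac1H\int_Q|u_1|+\int_Q|\pa_xu_1|\le H^{3/4}\|u\|_{L^8(P)}+H\|\nabla u\|_{L^2(P)}\les V^{3/4}\|u\|_{H^1(P)}.\]
The same bound holds on $S^-$. Let $e(u)$ be the symmetric part of $\nabla u$. Korn's inequality states that the distance in $H^1(P)$ from $u$ to the infinitesimal rigid motions is at most $C\|e(u)\|_{L^2(P)}$. Since $\mathcal L$ vanishes on these motions,
\[|\mathcal L(u)|\les V^{3/4}\|e(u)\|_{L^2(P)}.\]
The Riesz representation theorem, applied on the closed subspace $\{e(u):u\in H^1(P;\R^2)\}$ of $L^2(P;\R^{2\times2}_{\rm sym})$, provides $\sigma'$.
\end{proof}

\end{document}
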